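# Fractal sets of directions for the Teichmüller geodesic flow: Host's theorem in rank two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\sigma$ be an ergodic $\times p$-invariant measure of positive entropy. Consider a translation surface whose orbit closure has rank at most two, for instance any surface of genus two. We prove that $\sigma$-almost every slope gives a Teichmüller geodesic that equidistributes in the orbit closure. The dimension of $\sigma$ may be arbitrarily small. For missing-digit Cantor sets we also prove Oseledets' theorem, and we show that the slopes with a definite deviation in either theorem have smaller Hausdorff dimension than the Cantor set. The case of higher rank is left open.

## 1. Introduction

A theorem that holds at Lebesgue almost every point gives no information about the points of a prescribed Cantor set. Host's theorem [Ho] is the model for results that do. In the form given by Lindenstrauss and by Hochman and Shmerkin (see [HS]), it says that almost every point of an ergodic $\times p$-invariant measure of positive entropy is normal in every multiplicatively independent base.

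The corresponding question for diagonal flows has been studied on homogeneous spaces. For the same measures, Einsiedler, Fishman and Shapira [EFS] proved that almost every continued fraction contains every finite pattern. Shi [Sh] proved that limits of the averaged translates on the modular surface are multiples of Haar measure. Both results rest on arithmetic measure rigidity. For self-similar measures, Simmons and Weiss [SW] obtained pointwise equidistribution in spaces of lattices by the method of Benoist and Quint [BQ].

In strata, Chaika and Eskin [CE] proved that Lebesgue almost every direction on every surface is Birkhoff and Oseledets generic. Al-Saqban, Apisa, Erchenko, Khalil, Mirzadeh and Uyanik [A+] showed that the directions with Birkhoff deviation at least $\varepsilon$ have dimension less than $1$. Such bounds cannot be uniform in the test function and in $\varepsilon$, because bounded directions already have full dimension [KW]. They therefore do not give genericity for any fixed measure of dimension less than $1$. Recurrence is known for suitable fractal measures [MW].

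In this article we prove genericity on all orbit closures of rank at most two. The main case is rank two, where the flow is not locally homogeneous and its derivative involves the Kontsevich–Zorich cocycle.

### Formulation of Results

Let $\mathcal H$ be a stratum of unit-area abelian differentials, and let
$$g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad h_s=\begin{pmatrix}1&s\\0&1\end{pmatrix}.$$
The geodesic $g_th_sx$ corresponds to the direction $(-s,1)$ on $x$. The orbit closure $\mathcal M=\overline{\mathrm{SL}_2(\mathbb R)x}$ is an affine invariant submanifold, with affine measure $\nu_{\mathcal M}$ [EM, EMM]. Its **rank** is half the dimension of the image of its tangent space in absolute cohomology. The rank is at most two for surfaces of genus two, for lattice surfaces, and for all branched covers of these.

Fix an integer $p\ge2$.

### Birkhoff's Ergodic Theorem

**Theorem 1.1.** *Suppose $\mathcal M=\overline{\mathrm{SL}_2(\mathbb R)x}$ has rank at most two. Let $\sigma$ be a probability measure on $[0,1)$ that is invariant and ergodic under $s\mapsto ps \bmod 1$ and has positive entropy. Then for $\sigma$-almost every $s$ and every bounded continuous $f$,*
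$$\lim_{t\to\infty}\frac1t\int_0^tf(g_rh_sx)\,dr=\int f\,d\nu_{\mathcal M}.$$

Now let $\mathcal C$ be the set of numbers in $[0,1]$ whose base $p$ digits lie in a fixed set $\mathcal D$ with at least two elements. Let $\sigma_{\mathcal C}$ be the measure for which the digits are independent and uniform on $\mathcal D$. The next result is a version of [A+, Theorem 1.1] inside $\mathcal C$.

**Theorem 1.2.** *For $x$ and $f$ as above and every $\varepsilon>0$,*
$$\dim_H\Big\{s\in\mathcal C:\ \limsup_{t\to\infty}\Big|\frac1t\int_0^tf(g_rh_sx)\,dr-\int f\,d\nu_{\mathcal M}\Big|\ge\varepsilon\Big\}<\dim_H\mathcal C.$$

### Oseledets' Theorem for the Kontsevich–Zorich Cocycle

Let $\mathcal V$ be a continuous $\mathrm{SL}_2(\mathbb R)$-invariant subbundle of an exterior power of the Hodge bundle over $\mathcal M$. Assume that it has no proper nonzero $\nu_{\mathcal M}$-measurable invariant subbundle. Give it the Hodge norm, and let $\lambda_{\mathcal V}$ be its top Lyapunov exponent.

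**Theorem 1.3.** *For $x$ as above, every nonzero $v\in\mathcal V_x$, and $\sigma_{\mathcal C}$-almost every $s$,*
$$\lim_{t\to\infty}\tfrac1t\ln\|g_th_sv\|=\lambda_{\mathcal V}.$$
*For every $\varepsilon>0$, the set of $s\in\mathcal C$ with $\limsup_t|\frac1t\ln\|g_th_sv\|-\lambda_{\mathcal V}|\ge\varepsilon$ has Hausdorff dimension less than $\dim_H\mathcal C$.*

### Outline of Proofs and Paper Organization

All three theorems follow from a measure classification, Theorem 2.2. Section 3 shows that it applies to limits of orbit averages.

To prove the classification, we suppose that a limit measure is singular along horocycles. Section 4 shows that such a measure has few approximate translation symmetries.

In Section 5 we use this to compare two orbits with a long common future. They cannot be offset in the flow direction, since changing the digits of $s$ would turn the offset into a horocyclic translation. This is an entropy version of the drift arguments of [BQ, EM]. It also uses the asymptotic independence of past and future, an idea familiar from [BPS]. It follows that the affine spans of the unstable conditional measures form a set of dimension zero, while the classes of the horizontal foliations have positive dimension.

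In Section 6 we show that in rank two these two facts produce an invariant flag defined over a number field. The use of Liouville's inequality there follows a pattern from the study of self-similar sets with overlaps [H]. The monodromy acts on a graded piece of the flag by algebraic units that shadow the powers of $\sqrt p$. Baker's theorem rules this out.

Section 7 deduces the theorems, and Section 8 explains where the rank is used.

## 2. Preliminaries

### 2.1. Conventions and quoted results

From now on, logarithms and entropies are in base $p$, and $I(\cdot\,;\cdot)$ denotes mutual information. The letters $C$ and $c$ denote positive constants that may change from line to line. We write $[v]_j$ for the grid cube of side $p^{-j}$ containing $v$. Put $a=\operatorname{diag}(p^{1/2},p^{-1/2})$, so that $ah_s=h_{ps}a$.

We replace $\mathcal H$ by a finite cover that is a manifold, on which the zeros are labelled and the monodromy on absolute cohomology is trivial modulo $3$. It suffices to prove the theorems there.

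Let $H=H^1(S,\Sigma;\mathbb R)$. Write $\bar v$ for the absolute class of $v\in H$, and $\mathrm{Rel}$ for the kernel of $v\mapsto\bar v$. The monodromy is trivial on $\mathrm{Rel}$. Let $\langle\cdot,\cdot\rangle$ be the intersection form, pulled back to $H$. In period coordinates a surface is a pair $(\xi,y)\in H^2$ with $\langle\xi,y\rangle=1$, and
$$a(\xi,y)=(p^{1/2}\xi,p^{-1/2}y),\qquad h_s(\xi,y)=(\xi+sy,y).$$
Put $H_0=\{v:\langle v,\xi\rangle=\langle v,y\rangle=0\}$.

We use the norm $\|v\|_x=\sup_\gamma|v(\gamma)|/|\gamma|$ of [AGY], where $\gamma$ runs over saddle connections, and the associated metric $d$. An element $g$ changes the norm of a parallel class by a factor of at most $\|g\|$, and distances by a factor of at most $\|g\|^2$.

We use the following results.

**(F1)** [EM, EMM] There are countably many affine invariant submanifolds, and every closed $\mathrm{SL}_2(\mathbb R)$-invariant set is a finite union of them. Locally, each is a finite union of sheets $\{\xi,y\in\mathsf T\}$ with $\mathsf T\subset H$ a subspace. Every ergodic probability measure invariant under the upper triangular group is affine. By Mautner's phenomenon, affine measures are ergodic for $a$ and for the horocycle flow.

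**(F2)** The image of $\mathsf T$ in absolute cohomology is symplectic [AEM] and is defined over a real number field [W].

**(F3)** [F, Corollary 2.2] For every ergodic $g_t$-invariant probability measure, the Lyapunov exponents on $H_0$ lie in $(-1,1)$. The exponents on $\mathrm{Rel}$ are zero.

**(F4)** [MW, Section 6], following [KMS]. There is $C$ with the following property. Let $C\ell\le\ell'\le1/C$. Suppose a surface has $i\ge1$ disjoint saddle connections of length at most $\ell$, but no $i+1$ disjoint ones of length at most $\ell'$. Then one of the $i$ is crossed by no saddle connection shorter than $\ell'/C$.

**(F5)** Baker's theorem [B, Theorem 3.1]. For fixed positive algebraic numbers $\alpha_i$ there is $C$ such that, for integers $|k_i|\le J$ with $J\ge2$, the sum $\sum k_i\ln\alpha_i$ is either zero or at least $J^{-C}$ in absolute value.

**(F6)** [BEW, Theorem 1.3] For $\mathcal V$ as in Theorem 1.3, every probability measure on $\mathbb P(\mathcal V)$ that projects to $\nu_{\mathcal M}$ and is invariant under the upper triangular group is carried by the top Oseledets subspace.

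### 2.2. Adapted measures

Let $\Omega=\{0,\dots,p-1\}^{\mathbb Z}$. Let $P$ be the natural extension of $\sigma$ to $\Omega$, and let $\delta>0$ be its entropy. Put $s(b)=\sum_{i\ge1}b_ip^{-i}$. On $\Omega\times\mathcal H$ define
$$T(b,x)=(\text{shift of }b,\ ah_{b_1/p}\,x),\qquad z(b,x)=h_{s(b)}x.$$
Then $z\circ T=az$. Let $\mathcal X$ be the $\sigma$-algebra generated by $x$ and $b_{\le0}$.

**Definition 2.1.** A $T$-invariant probability measure $Q$ with marginal $P$ is **adapted** if the conditional law of $b_{>0}$ given $\mathcal X$ is $P(\cdot\mid b_{\le0})$.

Birkhoff averages in negative time show that invariant sets belong to $\mathcal X$ modulo $Q$. Hence the ergodic components of an adapted measure are adapted. Since $\delta>0$, the measures $P(\cdot\mid b_{\le0})$ have no atoms.

**Theorem 2.2.** *If $\mathcal M$ has rank at most two, every ergodic adapted measure on $\Omega\times\mathcal M$ equals $P\times\nu_{\mathcal N}$ for some affine invariant submanifold $\mathcal N\subset\mathcal M$.*

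In particular, every ergodic stationary measure on $\mathcal M$ for the random walk with steps $ah_{i/p}$, $i\in\mathcal D$, is affine.

Let $h_r$ act on the second factor of $\Omega\times\mathcal H$. Call a set **thin** if it meets every orbit of this action in a Lebesgue null set.

**Lemma 2.3.** *An ergodic adapted measure is either of the form $P\times\nu_{\mathcal N}$ or is carried by a thin set.*

*Proof.* If the leafwise measures along the $h_r$-orbits are singular, the second alternative holds. Otherwise, by Lebesgue differentiation, there is a set of positive measure of points $q$ at which the dilations of the leafwise measure converge, up to scale, to Lebesgue measure. The dilation by $p^n$ is the leafwise measure at $T^nq$. By recurrence and ergodicity, almost every leafwise measure is Lebesgue, so $Q$ is $h_r$-invariant.

The average of $z_*Q$ over one period of the geodesic flow is then some $\nu_{\mathcal N}$, by (F1). This expresses $\nu_{\mathcal N}$ as an average of geodesic translates of the fibre measures $Q_b$, which are horocycle invariant. Ergodicity of $\nu_{\mathcal N}$ gives $Q_b=\nu_{\mathcal N}$. ∎

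## 3. Analysis of Recurrence

This section makes no assumption on the rank. Fix $x$, and for $s=0.b_1b_2\ldots$ put $x_j=a^jh_{0.b_1\dots b_j}x$.

### 3.1. Fair sequences

A **test** consists of bounded numbers $\varphi_j$ and words $w_j$ of a fixed length $r$, both depending only on $b_1,\dots,b_j$. Its discrepancy is
$$\Delta_N(s)=\frac1N\sum_{j<N}\varphi_j\big(\mathbf 1[b_{j+1}\dots b_{j+r}=w_j]-P(w_j\mid b_1\dots b_j)\big).$$
Azuma's inequality, applied to each residue class of $j$ modulo $r$, gives
$$\sigma(|\Delta_N|>\varepsilon)\le Ce^{-cN}.\tag{3.1}$$

We will use only countably many tests. Call a sequence $(s_i,N_i)$ with $N_i\to\infty$ **fair** if the following hold.

1. $\Delta_{N_i}(s_i)\to0$ for each of these tests.
2. The word frequencies in the first $N_i$ digits of $s_i$ converge to $P$.
3. For each word $w$, the upper limit of the averages over $j<N_i$ of $|P(w\mid b_1\dots b_j)-P(w\mid b_{j-l+1}\dots b_j)|$ tends to $0$ as $l\to\infty$.

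By (3.1), martingale convergence and the ergodic theorem, the sequence $(s,N)_{N\ge1}$ is fair for $\sigma$-almost every $s$.

Along a fair sequence, the upper frequency of the times at which a test word $w_j$ equals the next $r$ digits is at most
$$\varepsilon_r=\int\max_{|w|=r}P(w\mid b_{\le0})\,dP,\qquad\text{and}\qquad\varepsilon_r\to0\text{ as }r\to\infty.\tag{3.2}$$

**Proposition 3.1.** *Along a fair sequence, the empirical measures of $(T^j(b,x))_{j<N_i}$ are tight, where we set $b_{\le0}=0$. Every limit $Q$ is adapted, and $Q(\Omega\times\mathcal N)=0$ for every affine invariant submanifold $\mathcal N$ not containing $x$.*

Adaptedness follows from the tests in which $w_j$ is constant and $\varphi_j$ is a continuous function of $x_j$ and of finitely many recent digits. We prove the other two assertions.

### 3.2. No escape of mass

Fix integers $t\gg r$. The step $g=a^th_s$ from $x_j$ to $x_{j+t}$ changes logarithmic lengths by at most $t/2+1$. Let $\operatorname{cr}\gamma$ be the length of the shortest saddle connection crossing $\gamma$. Define
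$$\alpha(\gamma)=\Big(\log\frac{\min(1,\operatorname{cr}\gamma)}{|\gamma|}-t-2\Big)^+,\qquad\beta(\gamma)=-\log|\gamma|,\qquad\Phi=\sum_{\alpha(\gamma)>0}\frac{\alpha\beta}{\alpha+\beta}.$$
If $\gamma$ contributes to $\Phi(x_j)$ or to $\Phi(x_{j+t})$, then $\operatorname{cr}\gamma>|\gamma|$ on $x_j$. Saddle connections with this property are pairwise disjoint, so their number is bounded. Both partial derivatives of $\alpha\beta/(\alpha+\beta)$ lie in $[0,1]$. Hence $\Phi$ always increases by at most $Ct$.

Each of these saddle connections gains at least $t/2-r-C$ in logarithmic length, unless $s$ lies in an interval of length $p^{-r}$. Suppose that the next $r$ digits avoid the resulting bounded list of words, which depends only on $x_j$. Then each $\alpha$ grows by at most $r+C$, and each $\beta$ falls by at least $t/4$. So $\Phi$ increases by at most $Cr$.

Suppose in addition that the systole $\ell$ of $x_j$ is very small. Let $i$ be maximal such that there are $i$ disjoint saddle connections of length at most $\ell^{2^{1-i}}$. By (F4) there is a very short $\gamma$ with $\operatorname{cr}\gamma\ge|\gamma|^{1/2}/C$. Thus outside a compact set $K_t$ some $\gamma$ has $\alpha\ge\beta/4\ge t$. Its term has $\beta$-derivative at least $1/25$, so $\Phi$ increases by at most $Cr-t/100$.

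We sum over $j<N_i$ and use $\Phi\ge0$ and (3.2). The upper frequency of the times with $x_j\notin K_t$ is then at most $C(\varepsilon_r+r/t)$. This proves tightness.

### 3.3. Avoidance of submanifolds

Suppose that $x\notin\mathcal N$ and $Q(\Omega\times\mathcal N)>0$. Let $e_t$ be the logarithm of the norm of the inverse of parallel transport on $H_0$ over $t$ steps. It is a continuous function with $|e_t|\le t/2+1$. By (F3),
$$c_0=\lim_{t\to\infty}\frac1t\int_{\Omega\times\mathcal N}(t/2-e_t)\,dQ>0.$$

Fix a compact set $K$ and integers $t\ge r$. Suppose that $x_j,x_{j+t}\in K$ and that $d(x_j,\mathcal N)$ is small enough in terms of $K$ and $t$. We claim that
$$\log d(x_{j+t},\mathcal N)\ge\log d(x_j,\mathcal N)+t/2-e_t-r-C_K,\tag{3.3}$$
unless the next $r$ digits form one of at most $C_K$ words determined by $x_j$.

To see this, take a point of $\mathcal N$ nearest to $x_{j+t}$ and apply $g^{-1}$. The resulting point $x_*$ lies on one of boundedly many sheets near $x_j$, given by a subspace $\mathsf T$. Let $(v_1,v_2)\in(H/\mathsf T)^2$ be the coordinates of $x_j$ modulo $\mathsf T$. For $s$ outside an interval of length $p^{-r}$,
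$$|v_1+sv_2|\ge c_Kp^{-r}d(x_j,\mathcal N).$$
Since $\mathsf T$ contains the tautological plane of $x_*$, the space $H/\mathsf T$ is a quotient of $H_0(x_*)$. Applying $a^t$ gives (3.3).

Now let $\Psi=(-\log d(\cdot,\mathcal N)-\Lambda)^+$. It is finite along the orbit and changes by at most $t+2$ in $t$ steps. The shell $|\log d(\cdot,\mathcal N)+\Lambda|\le t+2$ has $Q$-measure tending to $0$ as $\Lambda\to\infty$. Average $\Psi(x_{j+t})-\Psi(x_j)$ over $j<N_i$, and let first $i$ and then $\Lambda$ tend to infinity. This gives
$$0\le-c_0t+o(t)+r+C_K+Ct\big(Q(x\notin\operatorname{int}K)+C_K\varepsilon_r\big).$$
Choosing $K$, then $r$, then $t$ large gives a contradiction. This proves Proposition 3.1. ∎

## 4. Translations of Thin Sets

The following lemma is related to Hochman's inverse theorem for entropy [H]. We need a version for variables that are only approximately independent, and we prove it directly.

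**Lemma 4.1.** *Let $0<\delta_0\le1$, $\eta=\delta_0/20$ and $\rho>0$. There is no sequence, indexed by $m\to\infty$, of finitely valued random variables $X\in\mathbb R$ and $S\in[0,1)\cap p^{-m}\mathbb Z$ with the following properties.*

1. *$H(S)\ge\delta_0m$ and $I(X;S)+I(X+S;S)=o(m)$.*
2. *There are events $E_i$, $0\le i<m$, with $\sum_i\Pr(E_i)\ge(1-\eta)m$, such that the following holds. For every $s$ and every interval of length $p^{-i}$, the set of values that $X$ takes in that interval on $E_i\cap\{S=s\}$ has a $\rho p^{-i}$-neighbourhood of length at most $\eta p^{-i}/5$.*

*Proof.* **Step 1: rigid patterns.** Let $\mathcal R$ be the set of probability measures on $[0,1]$ that give mass at least $1/2$ to some closed set $F\subset[\eta,1-\eta]$ whose open $\rho$-neighbourhood has length at most $\eta/5$. This set is weakly compact. Put $d_0=\min(\rho/2,\eta/4)$.

We claim that no $\nu\in\mathcal R$ satisfies $\nu(\cdot+d)=c\nu$ on $(0,1-d)$ with $0<d\le d_0$ and $c>0$. If it did, the masses of the intervals $(jd,(j+1)d]\subset(0,1)$ would form a monotone sequence. An interval meeting $F$ has at least $\eta/(2d)$ others on each side, so its mass is at most $2d/\eta$. At most $\eta/(5d)$ intervals meet $F$. Hence $\nu(F)\le2/5$, a contradiction.

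Fix $l$ and a metric for the weak topology. By the claim and compactness, there is $\varepsilon>0$ with the following property.

> (∗) If $\nu'$ is a finite measure on $\mathbb R$ and $p^{-l}\le d\le d_0$, then the normalized restrictions of $\nu'$ and $\nu'(\cdot+d)$ to $[0,1)$ are not both $\varepsilon$-close to one element of $\mathcal R$.

In this compactness argument the ratio of the two normalizing constants stays in $[1/3,3]$, because elements of $\mathcal R$ give mass at least $1/2$ to $[\eta,1-\eta]$.

**Step 2: local patterns agree.** Translate $X$ so that, on average over $i<m$, it lies within $\eta p^{-i}$ of $p^{-i}\mathbb Z$ with probability at most $2\eta$. For a measure $\nu$, let $\nu^i$ be its normalized restriction to $[X]_i$, rescaled to $[0,1)$.

Let $\mu$ be the law of $X$, and let $\mu_s$ be its law given $S=s$. Let $\mu'$ be the law of $X+S$, and put $\mu'_s=\mu'(\cdot+s)$. By hypothesis 2 and Markov's inequality, $\mu_S^i\in\mathcal R$ with average probability at least $1-6\eta$.

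The two mutual informations are the expected relative entropies of $\mu_S$ with respect to $\mu$ and to $\mu'_S$. By the chain rule, the expected relative entropies of the components, evaluated at any fixed depth, sum to $o(m)$ over $i$. Pinsker's inequality shows that $\mu_S^i$, $\mu^i$ and $(\mu'_S)^i$ are pairwise $\varepsilon/2$-close with average probability $1-o(1)$.

**Step 3: counting.** Call $s$ *admissible* for $(X,i)$ if $\mu^i$ is $\varepsilon/2$-close both to $\mathcal R$ and to $(\mu'_s)^i$. By Step 2, $S$ is admissible with average probability at least $1-6\eta-o(1)$.

By (∗), two admissible values satisfy $p^i|s-s'|\notin[p^{-l},d_0]$. So the admissible values in a cell of level $i$ meet at most $4/d_0$ cells of level $i+l$. Therefore
$$H([S]_{i+l}\mid[S]_i,X)\le1+\log(4/d_0)+l\Pr(S\text{ is not admissible}).$$
The sum of the left sides over $i<m$ is at least $lH(S\mid X)-l^2$. For large $l$ we get $H(S\mid X)\le\delta_0m/2+o(m)$, contrary to hypothesis 1. ∎

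## 5. Independence of the Past and the Future

Throughout Sections 5 and 6, $Q$ is an ergodic adapted measure carried by a thin set. The rank is arbitrary in this section. Write $z_j=a^jz$ and $\mathfrak m=z_*Q$.

### 5.1. Sets and partitions

Let $\mathcal N$ be an affine invariant submanifold of minimal dimension with $\mathfrak m(\mathcal N)=1$. By (F1) and ergodicity, its self-intersection locus is null. Choose a point of $\operatorname{supp}\mathfrak m$ with a period chart in which $\mathcal N$ is a single sheet. Let $E$ be the corresponding subspace of absolute cohomology.

Let $D$ be a small ball about this point, so that $|\langle\xi,y'\rangle-1|\le1/4$ for any two points $(\xi,y),(\xi',y')$ of $D$. Choose its radius so that the $p^{-j/2}$-neighbourhoods of $\partial D$ have summable $\mathfrak m$-measures. Almost every radius has this property.

Let $Q_D$ be $Q$ conditioned on $z\in D$. For such a point, let $(\xi,y)$ be the coordinates of $z$, and put
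$$u=\xi-sy.$$
If $z_j\in D$ as well, its coordinates are
$$\xi_j=p^{j/2}M_j\xi,\qquad y_j=p^{-j/2}M_jy.$$
Here $M_j$ is the monodromy. It is an integral unimodular matrix that preserves $E$ and satisfies $\|M_j^{\pm1}\|\le Cp^{|j|/2}$.

Let $c_j$ be a blank symbol if $z_j\notin D$, and the monodromy since the previous visit otherwise. By Kac's formula and the bound on $M_j$, the variable $c_0$ has finite entropy. Put $\zeta_j=(b_j,c_j)$. Let $\mathsf h$ and $\mathsf h_c$ be the entropies of the processes $\zeta$ and $c$. Define the **future** and the **past** by
$$F_n=(\zeta_1,\dots,\zeta_n),\qquad\pi=(\zeta_{\le0},y).$$

By (F3) there is $\lambda\in(0,1)$ such that almost surely, for all $v\in H_0(z)$ and all $j\in\mathbb Z$,
$$C(z)^{-1}p^{-\lambda|j|/2}\|v\|_z\le\|v\|_{z_j}\le C(z)p^{\lambda|j|/2}\|v\|_z.\tag{5.1}$$

**Lemma 5.1.** *Almost surely, $Q(F_n\mid\pi)=Q(F_n\mid\zeta_{\le0})$.*

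*Proof.* Let $y_*$ be the second coordinate of the centre of $D$. At a visit $-j<0$, write $y_*=ty_{-j}+t'\xi_{-j}+v$ with $v\in H_0(z_{-j})$. Here $t\ge3/4$. By (5.1),
$$p^{-j/2}M_{-j}^{-1}y_*=ty+o(1).$$
So $\zeta_{\le0}$ determines the ray through $y$.

Let $\varrho$ be the value of $\log|y|$ at the last visit at or before time $0$. Then $\varrho\circ T^n-\varrho$ is a function of $\zeta_{\le n}$. Hence, for each real $t$, the martingale $\mathbb E[e^{it\varrho}\mid\zeta_{\le n}]$ has constant $L^2$ norm, and so it is constant in $n$. Thus $\varrho$ is independent of the future given $\zeta_{\le0}$. ∎

Put $\eta=\delta/40$. We fix three further objects.

- A compact thin set $\mathcal B$ with $Q(\mathcal B)>1-\eta/2$. By compactness there is $\rho'>0$ such that
$$\operatorname{Leb}\{|r|\le2:\ d(h_rq,\mathcal B)\le\rho'\}\le\eta/(5p)\qquad\text{for all }q\in\mathcal B.\tag{5.2}$$
- A finite partition $\mathcal P$ of $\mathcal H$ with $\mathfrak m$-null boundaries and $h_{\mathfrak m}(a,\mathcal P)\ge\mathsf h_c-\delta/10$.
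- A compact set $\mathcal K$ missing these boundaries, with $\mathfrak m(\mathcal K)>1-\eta'$. Here $\eta'$ is so small that at most $p^{\delta n/10}$ $\mathcal P$-names of length $n$ differ from a given name in at most $2\eta'n$ places.

Call a set $G\subset\{z\in D\}$ of positive measure **regular** if the following hold uniformly on $G$.

**(R1)** The estimate (5.1), and the ergodic theorem in both time directions for $D$, $\mathcal B$ and $\mathcal K$.

**(R2)** Both $Q(F_n)$ and $Q(F_n\mid\pi)$ equal $p^{-\mathsf hn+o(n)}$. Both $P(b_1\dots b_n)$ and $P(b_1\dots b_n\mid b_{\le0})$ equal $p^{-\delta n+o(n)}$. The Shannon–McMillan–Breiman theorem holds for $c_1\dots c_n$ and for backward $\mathcal P$-names.

**(R3)** Given $(x,b_{\le0})$, the pair $(\pi,u)$ takes boundedly many values on $G$.

There are regular sets of $Q_D$-measure arbitrarily close to $1$. For (R1) and (R2) this follows from Egorov's theorem and Lemma 5.1.

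For (R3), the Borel–Cantelli lemma lets us assume that $d(z_{-j},\partial D)>p^{-j/2}$ for all $j\ge j_0$, with $j_0$ large. Changing $s$ moves $z_{-j}$ by $O(p^{-j})$, so it does not affect $\zeta_{\le-j_0}$. The remaining symbols, together with $y$ and $u$, are determined by the pattern of visits after time $-j_0$ and by the value of $s$ to a fixed precision.

Subsets of positive measure of a regular set are regular. We will shrink $G$ several times.

Suppose that $q,q'\in G$ have the same $F_n$. Their last visit $j\le n$ satisfies $j=n-o(n)$. Decompose $\xi'_j$ along $\xi_j$, $y_j$ and $H_0(z_j)$, and apply (5.1). This gives
$$\xi'=\xi/\langle\xi,y'\rangle+O(p^{-(1-\lambda)n/3}).\tag{5.3}$$

We need almost sure statements, so we prove our entropy estimates for conditioned measures. A **tame sequence** is a sequence of probability measures $Q_n\le n^2Q$ on a regular set $G$, where $n$ runs through an infinite set of integers.

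**Lemma 5.2.** *Under a tame sequence, for every $n'=O(n)$,*
$$I(\pi;F_{n'})=o(n),\qquad I(\pi,u;b_1\dots b_{n'})=o(n),\qquad H(b_1\dots b_{n'})=\delta n'+o(n).$$
*The words $c_1\dots c_n$ and the backward $\mathcal P$-names have the same entropy rates as under $Q$.*

*Proof.* By (R2), the joint law of $(\pi,F_{n'})$ is at most $p^{o(n)}$ times a product probability measure. This bounds the mutual information. By adaptedness, the same argument applies to $(\mathcal X,b_1\dots b_{n'})$. By (R3), adjoining $(\pi,u)$ to $\mathcal X$ costs $O(1)$. The entropy statements follow directly from (R2). ∎

### 5.2. The future determines the scale

By (5.3), the future determines the direction of $\xi$. Thinness forces it to determine the length of $\xi$ as well.

**Proposition 5.3.** *There is an integer $K_0$ such that $H([\xi]_{2n}\mid F_{K_0n})=o(n)$ under every tame sequence.*

*Proof.* Let $m$ and $k$ be fixed integer multiples of $n$ with
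$$m\ge12n/\eta,\qquad k\ge m+2n,\qquad(1+\lambda)(k+m)/2<k.$$
Choose $K_0$ with $(1-\lambda)K_0n/3\ge2k$. Sample $q$ and $q'$ from $Q_n$, conditionally independently given $F=F_{K_0n}$.

**Step 1: a common future.** By (5.3), there are functions $\tilde\xi$ and $\tilde u$ of $(\pi,F)$ that lie within $O(p^{-2k})$ of $\xi$ and $u$. Put $U=[\tilde u]_{2k}$, and define $U'$ similarly. The vector $u$ determines $U$ up to boundedly many choices. Also $I(\pi';\pi,F)=I(\pi';F)$. Lemma 5.2 therefore gives
$$I(\pi,\pi',U;\,b_1\dots b_{k+m})=o(n),\tag{5.4}$$
and the same holds with $U'$ in place of $U$.

Let $Z=(\pi,\pi',b_1\dots b_k,[\tilde\xi]_k)$. Let $\xi^\circ$ be the centre of $[\tilde\xi]_k$, rescaled so that $\langle\xi^\circ,y\rangle=1$. Put
$$\kappa=1-\langle\xi^\circ,y'\rangle^2.$$
Both $\xi^\circ$ and $\kappa$ are functions of $Z$. We have $\langle\xi^\circ,\xi\rangle=O(p^{-k})$ and $\langle\xi^\circ,u\rangle=\langle\xi^\circ,\xi\rangle-s$. Together with (5.3), this gives the basic identity
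$$\langle\xi^\circ,y'\rangle\langle\xi^\circ,u'\rangle=\langle\xi^\circ,u\rangle+\kappa s+O(p^{-2k}).\tag{5.5}$$

We will show that $|\kappa|<p^{-2n}$ with probability tending to $1$. On that event $\xi'=\xi+O(p^{-2n})$. Since $H([\xi]_{2n}\mid F)=H([\xi]_{2n}\mid F,q')$, the proposition will follow.

**Step 2: hypothesis 1 of Lemma 4.1.** On the event $|\kappa|\ge p^{-2n}$, let $X$ be $p^k\langle\xi^\circ,u\rangle/\kappa$ rounded to $p^{-m}\mathbb Z$. Let $S=0.b_{k+1}\dots b_{k+m}$.

The data $(\pi,\pi',U,b_1\dots b_k)$ determine $(Z,X)$ up to boundedly many choices. The data $(\pi,\pi',U',b_1\dots b_k)$ determine $\xi'$, and hence $\xi$, to within $O(p^{-k})$. By (5.5), they determine $(Z,X+S)$ up to boundedly many choices. So by (5.4), the sum $I(X;S)+I(X+S;S)$, computed conditionally on $Z$, has integral $o(n)$ over our event.

Similarly $H(S\mid Z)\ge\delta m-o(n)$. By (R2), $S$ takes at most $p^{\delta m+o(n)}$ values for each value of $Z$. Hence its conditional entropy is at least $\delta m/2$ with probability tending to $1$.

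Suppose the probability of $|\kappa|\ge p^{-2n}$ does not tend to $0$. Along a subsequence we can then fix a value of $Z$ in this event for which hypothesis 1 holds with $\delta_0=\delta/2$.

**Step 3: hypothesis 2 of Lemma 4.1.** Choose the integer $j_1\in[-2,2n]$ for which $\kappa_1=\kappa p^{j_1}$ satisfies $1/p<|\kappa_1|\le1$. For $i\le m-3n$, put $j=k+i+j_1$ and $E_i=\{T^jq\in\mathcal B\}$. For larger $i$ put $E_i=\emptyset$. By (R1), $\sum_i\Pr(E_i)\ge(1-\eta)m$.

Let $q,q^*\in E_i$ have the same values of $Z$ and $S$, with $|X^*-X|\le p^{-i}$. They have the same $y$, and $\xi^*-\xi=O(p^{-k})$. Write $\xi^*-\xi=ry+v$ with $v\in H_0(z)$. Then $v=O(p^{-k})$ and
$$r=\langle\xi,\xi^*\rangle=\kappa p^{-k}(X^*-X)+O(p^{-k-m}).$$
The map $a^j$ sends the straight segment from $z$ to $z^*$ to a straight segment starting at $z_j$. Its velocity has horocyclic part
$$p^jr=\kappa_1p^i(X^*-X)+O(p^{-n}).$$
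The rest of its velocity has norm $O(p^{(1+\lambda)j/2-k})=o(1)$. Since $\mathcal B$ is compact,
$$d\big(T^jq^*,\ h_{\kappa_1p^i(X^*-X)}T^jq\big)=o(1)$$
uniformly. Both $T^jq$ and $T^jq^*$ lie in $\mathcal B$. So (5.2) gives hypothesis 2, with $\rho$ a small fixed multiple of $\rho'$. This contradicts Lemma 4.1. ∎

### 5.3. The affine spans have dimension zero

Let $A=A(\pi)\subset E$ be the affine span of the conditional law of $\bar\xi$ given $\pi$. It lies in the hyperplane $\langle\cdot,\bar y\rangle=1$.

At a visit $j>0$, the past of $T^jq$ carries the same information as $(\pi,F_j)$. Hence $A(T^jq)\subset p^{j/2}M_jA(q)$. By ergodicity $\dim A$ is almost surely constant, so
$$A(T^jq)=p^{j/2}M_jA(q).\tag{5.6}$$

Given $\mathcal X$, the pair $(\pi,u)$ takes countably many values and $s$ has no atoms. Since $\bar\xi=\bar u+s\bar y$, it follows that $\bar y$ belongs to the direction space of $A$.

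**Proposition 5.4.** *There is a regular set on which the values of $A$ form a set of box dimension zero.*

*Proof.* Fix $\varepsilon>0$ and a regular set $G$. Consider the points of $G$ at which $Q_D([\xi]_{2n}\mid F_{K_0n})<p^{-\varepsilon n}$. Suppose they had measure at least $n^{-2}$ for infinitely many $n$. Conditioning on them would give a tame sequence with $H([\xi]_{2n}\mid F_{K_0n})\ge\varepsilon n-2\log n$, contrary to Proposition 5.3.

By the Borel–Cantelli lemma and Egorov's theorem, we may therefore shrink $G$ slightly so that each word $F_{K_0n}$ is compatible on $G$ with only $p^{o(n)}$ cubes $[\xi]_{2n}$.

Let $e=\dim A$, and take $G$ of nearly full measure. There are $c>0$ and a set $\Pi$ of pasts, of positive measure, with the following property. For $\pi\in\Pi$, with probability at least $c$, a sample of $e+1$ conditionally independent points lies in $G$ and its vectors $\bar\xi$ span a simplex of volume at least $c$.

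Let $\mathcal W(\pi)$ be the set of tuples of words $F_{K_0n}$ arising from such samples. By (R2), it has $Q^{\otimes(e+1)}$-measure at least $p^{-o(n)}$. On the other hand, a given tuple belongs to $\mathcal W(\pi)$ only if $A(\pi)$ lies within $O(p^{-2n})$ of one of $p^{o(n)}$ affine spaces. So any $Cp^{-2n}$-separated subset of $A(\Pi)$ has at most $p^{o(n)}$ elements. ∎

### 5.4. The horizontal classes have positive dimension

**Proposition 5.5.** *Every regular set contains a regular set $G$ such that $Q\{q\in G:|\bar y-v|\le r\}\le Cr^{\delta/8}$ for all $v$ and $r$.*

*Proof.* Put $Y=[\bar y]_{2n}$. We show that every tame sequence satisfies
$$H(Y)\ge2\delta n/5-o(n).\tag{5.7}$$
This suffices. There are at most $p^{\delta n/4}$ cubes $Y$ of $Q_D$-measure greater than $p^{-\delta n/4}$. By (5.7), their union meets $G$ in measure less than $n^{-2}$ for large $n$. The Borel–Cantelli lemma then gives the proposition.

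To prove (5.7), we bound $\mathsf h_c$ from above using the past and from below using the future. Put
$$\Upsilon=[y]_{n/2},\qquad\Xi=[\xi]_{n/2},\qquad Z=([\bar u]_{2n},Y),\qquad\mathbf b=b_1\dots b_n.$$

**The upper bound.** Let $\rho>0$ be small. Suppose that two points of $G$ have the same $Y$ and satisfy $|\xi-\xi'|\le\rho$ and $|y-y'|\le\rho p^{-n/2}$. Then $y-y'$ is a vector of $\mathrm{Rel}$ plus an error $O(p^{-2n})$.

For $j\le n$ with $z_{-j}\in\mathcal K$, the image under $a^{-j}$ of the segment from $z$ to $z'$ therefore has initial speed at most $C_{\mathcal K}\rho+o(1)$. So $z_{-j}$ and $z'_{-j}$ lie in the same atom of $\mathcal P$. Thus $(\Upsilon,Y)$ determines the backward name up to $O(p^{\delta n/10})$ choices, and
$$\mathsf h_cn\le H(\Upsilon)+H(Y)+\delta n/5+o(n).\tag{5.8}$$

**The lower bound.** Suppose that two points of $G$ have the same $Z$ and the same $c_1\dots c_n$. Let $j=n-o(n)$ be their last visit. Then
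$$s'-s+O(p^{-2n})=\langle\xi,\xi'\rangle=p^{-j}\langle\xi_j,\xi'_j\rangle=O(p^{-j}).$$
Also $\xi-\xi'=(s-s')y+v+O(p^{-2n})$ with $v\in\mathrm{Rel}$. Applying $p^{j/2}M_j$ shows that $v=O(p^{-j/2})$. So $Z$ and $c_1\dots c_n$ determine $(\mathbf b,\Xi)$ up to $p^{o(n)}$ choices. By Lemma 5.2,
$$\mathsf h_cn\ge\delta n+H(\Xi\mid Z,\mathbf b)-o(n).\tag{5.9}$$

Put $R=([u]_{n/2},\Upsilon)$, and draw a second sample $(\mathbf b',\Xi')$ conditionally independently given $(R,Z)$. By Lemma 5.2, both $I(R,Z;\mathbf b,\mathbf b')$ and $I(\mathbf b;\mathbf b')$ are $o(n)$. For each $\varepsilon>0$, the event $|s-s'|<p^{-\varepsilon n}$ is exponentially unlikely under the product of the marginals, by (R2). So its probability tends to $0$.

The vectors $u+sy$ and $u+s'y$ determine $u$ and $y$, with a loss of precision $O(|s-s'|^{-1})$. Hence
$$H(R\mid Z)\le2H(\Xi\mid Z,\mathbf b)+o(n).$$
Since also $H(R\mid Z)\ge H(\Xi,\Upsilon\mid Z,\mathbf b)-O(1)$, we obtain
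$$H(\Xi\mid Z,\mathbf b)\ge H(\Upsilon\mid\Xi,Z,\mathbf b)-o(n).$$

Finally, put $W=([\xi]_{2n},b_1\dots b_{2n})$. The pair $(Y,W)$ determines $(\Xi,Z,\mathbf b)$ up to boundedly many choices. By Lemma 5.2 and Proposition 5.3, $I(\pi;W)=o(n)$. Therefore
$$H(\Xi\mid Z,\mathbf b)\ge H(\Upsilon)-H(Y)-o(n).$$
Together with (5.8) and (5.9), this gives (5.7). ∎

## 6. Rigidity in Rank Two

Assume now that $\dim E\le4$. Fix a regular set $G$ on which the conclusions of Propositions 5.4 and 5.5 both hold.

### 6.1. An invariant flag

Let $L$ be the direction space of $A$, and let $V$ be its linear span. We know that $\bar y\in L\subset\bar y^\perp$.

If $A$ were a line or a hyperplane of $E$, then $\bar y$ would be a locally Lipschitz function of $A$. This is incompatible with the two propositions. Hence $\dim E=4$ and $\dim L=2$. Thus $L$ is Lagrangian, and $V=w^\perp$ for a unit vector $w\in L$. We obtain a flag
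$$\mathbb Rw\subset L\subset V\subset E.$$

**Proposition 6.1.** *For almost every $q\in G$, this flag is defined over $\overline{\mathbb Q}$.*

*Proof.* Let $K$ be a large constant, and put $c_1=(1-\lambda)/4$. Label each $q\in G\cap T^{-n}G$ by the cells of diameter $p^{-Kn}$ that contain $A(q)$ and $A(T^nq)$. Only $p^{o(n)}$ labels occur.

**Step 1: partners.** We seek points $q^{(1)},q^{(2)}\in G\cap T^{-n}G$ with the same label as $q$, such that
$$|\bar y_n-\bar y_n^{(1)}|>p^{-c_1n},\qquad|\langle\xi,\xi^{(2)}\rangle|>p^{-c_1n}.\tag{6.1}$$

If $q^{(1)}$ does not exist, all points with the label of $q$ have $\bar y_n$ in one ball of radius $p^{-c_1n}$. By Proposition 5.5, that label has exponentially small measure.

If $q^{(2)}$ does not exist, every $q'$ with the label of $q$ satisfies $|\langle\xi,u'\rangle+s'\langle\xi,y'\rangle|\le p^{-c_1n}$. Given $(x',b'_{\le0})$, this confines $s'$ to boundedly many intervals of length $O(p^{-c_1n})$, by (R3). By (R2), the label again has exponentially small measure.

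By the Borel–Cantelli lemma, almost every $q\in G$ has both partners for all large $n$ with $T^nq\in G$. Fix such a point $q$ whose returns to $G$ have positive density.

**Step 2: almost triangular matrices.** Let $B_i$ be the restriction to $E$ of $M_n(q^{(i)})^{-1}M_n(q)$. By (F2), its entries in a fixed algebraic basis have bounded degree and logarithmic height $O(n)$. The implied constant does not depend on $K$.

Write $\approx$ for equality up to $O(p^{-K'n})$, where $K'$ may change from line to line and tends to infinity with $K$. Liouville's inequality says that an algebraic number of bounded degree and height $O(n)$ is either zero or at least $p^{-O(n)}$ in absolute value.

By (5.6), $B_i$ maps each of $\bar\xi$, $\bar\xi+\bar y$ and $\bar\xi+w$ into $A(q)$, up to $\approx$. Complete $w,\bar y,\bar\xi$ to a basis with a vector $v$ symplectically orthogonal to $\bar\xi$ and $\bar y$ and satisfying $\langle v,w\rangle=1$. Since $B_i$ is symplectic, in this basis
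$$B_i\approx\begin{pmatrix}\chi_i&\tau_i&*&*\\0&1&\ell_i&*\\0&0&1&-\tau_i/\chi_i\\0&0&0&1/\chi_i\end{pmatrix}.$$

We claim that $|\tau_1|\ge1$ and $|\ell_2|\ge p^{-n}$ for large $n$. For the first inequality, note that
$$\bar y_n-\bar y_n^{(1)}=p^{-n/2}M_n(q^{(1)})\big(B_1\bar y-\bar y^{(1)}\big),\qquad B_1\bar y-\bar y^{(1)}\approx(\pm\tau_1+O(1))\,w^{(1)}.$$
The vector $w^{(1)}$ is the absolute class of a vector in $H_0(z^{(1)})$. So (5.1) and (6.1) give $p^{-c_1n}\le C(|\tau_1|+1)p^{-2c_1n}$.

For the second inequality,
$$O(p^{-n})=p^{-n}\langle\xi_n,\xi^{(2)}_n\rangle=\langle B_2\bar\xi,\bar\xi^{(2)}\rangle\approx\langle\xi,\xi^{(2)}\rangle-\ell_2,$$
and we use (6.1) again.

**Step 3: algebraic approximations.** Let $\theta_i$ be the root of $\theta+\theta^{-1}=\operatorname{tr}B_i-2$ nearest to $\chi_i$. Then $\theta_i\approx\chi_i$. If $\theta_i=-1$, Liouville's inequality gives $\det(B_i+1)=0$. This is impossible, because the monodromy is trivial modulo $3$. Define
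$$N=\begin{cases}(B_i-1)^2(B_i-\theta_i^{-1})&\text{if }\theta_i\ne1\text{ for some }i,\\(B_1-1)(B_2-1)(B_1-1)&\text{if }\theta_1=\theta_2=1.\end{cases}$$
In both cases $N$ maps the unit ball of $E$ into $\mathbb Cw$, up to $\approx$. In the first case,
$$Nw\approx(\theta_i-1)^2(\theta_i-\theta_i^{-1})\,w.$$
In the second case, $Nv\approx-\tau_1^2\ell_2\,w$. Thus $\|N\|\ge p^{-O(n)}$ in both cases.

The largest column of $N$ in the algebraic basis therefore spans a line $\Lambda_n\approx\mathbb Cw$ of bounded degree and height $O(n)$. Successive large return times $n<n'$ to $G$ satisfy $n'\le2n$. If $K$ is large, Liouville's inequality forces $\Lambda_n=\Lambda_{n'}$. So the sequence $\Lambda_n$ is eventually constant, and $\mathbb Rw$ and $V=w^\perp$ are algebraic.

Finally, fix an algebraic vector $v'\in V\setminus L$. Modulo $w$, and up to $\approx$, the vector $(B_2-1)v'$ is a fixed nonzero multiple of $\ell_2\bar y$. The same argument in $E/\mathbb Rw$ shows that $L$ is algebraic. ∎

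### 6.2. Proof of Theorem 2.2

By Lemma 2.3, it is enough to derive a contradiction from the assumption that $Q$ is carried by a thin set.

There are countably many algebraic flags. So on a set $G'\subset G$ of positive measure, $L$ and $V$ are constant and are defined over a real number field $\mathbf k$. Fix a linear form $\psi$ on $V$ with kernel $L$. On $G'$ we have
$$A(q)=\{v\in V:\psi(v)=r(q)\}.$$
We may assume that $|r|$ is bounded above and below. By Proposition 5.4, $r(G')$ has box dimension zero.

Suppose that $q$ and $T^jq$ both lie in $G'$, with $j\ge1$. By (5.6), $M_j$ preserves $L$ and $V$. It acts on $V/L$ by some $\vartheta\in\mathbf k$, and
$$r(T^jq)=p^{j/2}\vartheta\,r(q).$$
The number $\vartheta$ is an eigenvalue of a unimodular integer matrix. So it is a unit, and all its conjugates are $O(p^{j/2})$. By Dirichlet's unit theorem, $\vartheta=\pm\prod\epsilon_i^{k_i}$ for fixed units $\epsilon_i$ and integers $k_i=O(j)$.

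Since $p$ is not a unit, $p^j\vartheta^2\ne1$. Now (F5) gives
$$|r(T^jq)-r(q)|\ge c\,j^{-C}.$$
Consider the points of $G'$ at which $r$ lies in a given interval of length $\varepsilon$. They cannot return to this set before time $c\,\varepsilon^{-1/C}$, so the set has measure $O(\varepsilon^{1/C})$. But $\varepsilon^{-o(1)}$ such intervals cover $r(G')$. Hence $Q(G')=0$, a contradiction. ∎

## 7. Genericity and Large Deviations

### 7.1. Proof of Theorem 1.1

Let $Q$ be a limit of empirical measures along a fair sequence. By Proposition 3.1 and Theorem 2.2, its ergodic components have the form $P\times\nu_{\mathcal N}$ with $\mathcal N\subset\mathcal M$. There are countably many proper $\mathcal N$. None of them contains $x$, so none carries mass. Hence $Q=P\times\nu_{\mathcal M}$.

Apply this to the average of $f(g_tz)$ over $0\le t\le\frac12\ln p$. It follows that the Birkhoff averages converge to $\int f\,d\nu_{\mathcal M}$ along every fair sequence, and in particular for $\sigma$-almost every $s$. ∎

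### 7.2. Proof of Theorem 1.2

Choose a compactly supported cutoff $0\le\phi\le1$ with $\int\phi\,d\nu_{\mathcal M}$ close to $1$. A deviation for $f$ forces a deviation for $f\phi$ or for $\phi$. So we may assume that $f$ has compact support.

Let $\mathcal E_N$ be the set of $s\in\mathcal C$ whose average over $N$ steps deviates by at least $\varepsilon/3$. For $\sigma_{\mathcal C}$, condition 2 of fairness follows from the tests, and condition 3 is automatic.

Suppose that $\sigma_{\mathcal C}(\mathcal E_N)\ge e^{-o(N)}$ along a subsequence. Then (3.1) and a diagonal argument give a fair sequence with $s_i\in\mathcal E_{N_i}$, contrary to Section 7.1. Hence $\sigma_{\mathcal C}(\mathcal E_N)\le Cp^{-cN}$ for some $c>0$.

On a cylinder of length $N$, the average varies by $o(1)$. So the points with deviation at least $2\varepsilon/3$ at step $N$ are covered by $C|\mathcal D|^Np^{-cN}$ intervals of length $p^{-N}$. The exceptional set lies in the limsup of these sets. As in [A+, Section 2], its dimension is at most $\max(0,\dim_H\mathcal C-c)$. ∎

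### 7.3. Proof of Theorem 1.3

Add the line through the transported vector $v$ to the state, and add the corresponding tests. Along a fair sequence we obtain limit measures $\hat Q$ on $\Omega\times\mathbb P(\mathcal V)$. They project to $P\times\nu_{\mathcal M}$, and under them $b_{>0}$ is independent of $(x,[v],b_{\le0})$. The growth rate of $v$ converges to the $\hat Q$-integral of the one-step logarithmic expansion, which is a bounded continuous function.

Let $\mathcal F(z)\subset\mathcal V_z$ be the subspace of vectors whose forward upper exponent is less than $\lambda_{\mathcal V}$. Suppose the limiting rate is not $\lambda_{\mathcal V}$. Then the event $h_sv\in\mathcal F(h_sx)$ has positive $\hat Q$-measure. This event is invariant, so modulo $\hat Q$ it does not depend on $b_{>0}$. Hence the subspace
$$\mathcal U(x)=\{v:\ h_sv\in\mathcal F(h_sx)\text{ for }\sigma_{\mathcal C}\text{-almost every }s\}$$
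is nonzero on a set of positive $\nu_{\mathcal M}$-measure.

For $\gamma_i=ah_{i/p}$ with $i\in\mathcal D$, we have $\gamma_i\mathcal U(x)\subset\mathcal U(\gamma_ix)$. Each $\gamma_i$ preserves $\nu_{\mathcal M}$ and is ergodic. So equality holds, and $\mathcal U\ne0$ almost everywhere.

The elements of $\mathrm{SL}_2(\mathbb R)$ that preserve a measurable subbundle form a closed subgroup. For $\mathcal U$ this subgroup contains $\gamma_i^{-1}\gamma_j=h_{(j-i)/p}$ and its conjugates by powers of $\gamma_i$. It therefore contains every $h_s$, and also $a$. In particular $\mathcal U\subset\mathcal F$ almost everywhere.

The translates of $\mathcal U$ by the rational powers of $a$ span a nonzero subbundle of $\mathcal F$ that is invariant under the upper triangular group. By amenability, its projectivization carries an invariant lift of $\nu_{\mathcal M}$. This contradicts (F6).

So the growth rate tends to $\lambda_{\mathcal V}$ along every fair sequence, which proves the first assertion. The norm $\|a^Nh_sv\|$ varies by a bounded factor on a cylinder of length $N$. The dimension bound now follows as in Section 7.2. ∎

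## 8. Orbit Closures of Higher Rank

We have not been able to remove the hypothesis on the rank.

**Question 8.1.** Does Theorem 2.2 hold for every affine invariant submanifold?

A positive answer would give Theorems 1.1–1.3 for all translation surfaces, because the rank is used only in Section 6. In any rank, a counterexample would have to satisfy Propositions 5.4 and 5.5. What is missing is the algebraicity of $L$ and $V$. In higher rank the matrices $B_i$ could preserve a positive-dimensional family of flags, and then Liouville's inequality no longer singles out one of them.
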